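\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Con}[Thm]{Conjecture}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Not}[Thm]{Notation}

\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\bP{\mathbf P}\def\one{\mathbf 1}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cH{\mathcal H}
\def\cM{\mathcal M}\def\cO{\mathcal O}\def\cP{\mathcal P}\def\cR{\mathcal R}\def\cS{\mathcal S}
\def\UUU{\mathfrak U}\def\Db{\mathrm D^b}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\Hom}{Hom}
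\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Spec}{Spec}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{The Standard Slice of Stability Conditions on Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a smooth polarized variety $(X,H)$, Chunyi Li proposed a family $\mathrm{Stab}^*_H(X)$ of Bridgeland stability conditions parametrized by pairs of interlacing polynomials. Assuming that it exists, he derived its uniqueness, a vanishing theorem and sharp bounds on the Chern characters of stable objects. The family does not exist on every variety. We prove that it exists on every smooth complete intersection in projective space, of any dimension and multidegree. No lower bound on the volume and no correction to the Chern character is needed. The same holds for complete intersections in products of projective spaces and a polarized abelian variety. In dimension three, this gives the original Bayer--Macr\`i--Toda inequality for all these polarized varieties.
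\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a recent theorem of Li \cite{Li26}, every smooth complex projective variety carries stability conditions in the sense of Bridgeland \cite{Bri07}. They are restricted from an ambient projective space. Consequently their volume has to be large compared with the degrees of the defining equations, and their central charges involve the Todd class of the normal bundle.

An earlier conjecture of Li \cite{Li25} describes a much larger family, which reaches down to volume zero. The purpose of this paper is to prove that conjecture for complete intersections.

\subsection{The conjecture and the main theorem}
Let $(X,H)$ be a connected smooth polarized variety over $\C$ of dimension $n\geq1$. Let $\Lambda_H$ be the image of
\[
\lambda_H\colon K(X)\to\Q^{n+1},\qquad [E]\mapsto (H^n\ch_0(E),H^{n-1}\ch_1(E),\dots,\ch_n(E)).
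\]

\begin{Not}\label{not:intro}
Put $\gamma_n(t)=(1,t,\dots,t^n/n!)$ and $\gamma_n(+\infty)=(0,\dots,0,1)$. A polynomial $g\in\C[x]$ of degree at most $n$ defines a central charge
\[
Z_g(E)\coloneqq\sum_{l=0}^n g^{(l)}(0)\,H^{n-l}\ch_l(E),\qquad\text{so that } Z_g(\gamma_n(t))=g(t).
\]
Let $\cS_n$ be the set of monic polynomials of degree $n$ with all roots in the open upper half-plane, and let
\[
\UUU_n\coloneqq\{cZ_g: g\in\cS_n,\ c\in\C^*,\ 0\leq\arg c<\pi\}.
\]
By the Hermite--Biehler theorem, this is the set defined in \cite[Notation 1.2]{Li25} by the interlacing of the real and imaginary parts.
\end{Not}

\begin{Con}[{\cite[Conjecture 1.1]{Li25}}]\label{conj}
There is a family $\Stab_H^*(X)$ of stability conditions on $\Db(X)$ with respect to $\Lambda_H$ such that:
\begin{enumerate}[(a)]
\item taking the central charge maps $\Stab^*_H(X)$ homeomorphically onto $\UUU_n$;
\item $\Stab^*_H(X)$ is preserved by $\otimes\cO_X(H)$.
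\end{enumerate}
\end{Con}

The main theorem of \cite{Li25} has this conjecture as its hypothesis. We remove the hypothesis for the following varieties.

\begin{Thm}\label{thm:main}
Conjecture \ref{conj} holds for every smooth complete intersection $X\subset\bP^N$ with its hyperplane class.

More generally, let $Y=A\times\bP^{N_1}\times\dots\times\bP^{N_s}$, where $s\geq0$ and $A$ is an abelian variety, possibly a point, with an ample line bundle $\Theta$. Call the line bundles $\Theta^{a_0}\boxtimes\cO(a_1,\dots,a_s)$ with all $a_b\geq0$ \emph{standard}. Let $X\subset Y$ be a connected smooth subvariety of codimension $c\geq 0$ which is the zero scheme of sections of $c$ standard line bundles. Let $H$ be the restriction of an ample standard line bundle. Then Conjecture \ref{conj} holds for $(X,H)$.
\end{Thm}

Together with \cite[Theorem 1.3]{Li25}, this gives the following unconditional statements.

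\begin{Cor}\label{cor:main}
Let $(X,H)$ be as in Theorem \ref{thm:main}, let $\sigma\in\Stab_H^*(X)$, and let $E,F$ be $\sigma$-stable.
\begin{enumerate}[(1)]
\item (Uniqueness) The family $\Stab^*_H(X)$ is unique up to an even shift.
\item (Points) The $\sigma$-stable objects of character $(0,\dots,0,*)$ are exactly the shifts of skyscraper sheaves.
\item (Vanishing) If $\phi_\sigma(E)\geq\phi_\sigma(F)$ and neither object is a shifted skyscraper sheaf, then $\Hom(E(mH),F)=0$ for all $m\geq1$.
\item (Bogomolov type inequality) Let $f\neq0$ be a real polynomial such that $Z_f$ is a linear combination of $\Re Z_\sigma$ and $\Im Z_\sigma$ vanishing on $E$. Let $t_1<\dots<t_n\leq+\infty$ be its roots. Then $\lambda_H(E)=\pm\sum_l(-1)^la_l\gamma_n(t_l)$ with all $a_l\geq0$.
\end{enumerate}
\end{Cor}

\begin{Cor}\label{cor:bmt}
Let $(X,H)$ be a threefold as in Theorem \ref{thm:main}, and let $\alpha>0$ and $\beta\in\R$. Then every $\nu_{\alpha,\beta}$-stable object $E\in\Coh^\beta(X)$ with $\nu_{\alpha,\beta}(E)=0$ satisfies the inequality conjectured in \cite{BMT14}:
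\begin{equation}\label{eq:bmt}
\ch_3^{\beta}(E)\leq\tfrac{\alpha^2}{6}H^2\ch_1^\beta(E).
\end{equation}
\end{Cor}

The notation for tilt stability is recalled in Section \ref{sec:3fold}.

\begin{Rem}\label{rem:intro}
We compare these results with earlier work and describe their limits.
\begin{enumerate}[(1)]
\item In \cite{Li25}, Conjecture \ref{conj} is verified for curves, for surfaces, and for threefolds satisfying \eqref{eq:bmt}. These include $\bP^3$, the quadric, the other Fano threefolds of Picard rank one, and abelian threefolds \cite{Mac14,Sch14,Li19,MP16,BMS16}. The cases of $\bP^n$ and of abelian varieties, expected in \cite[Remark 1.4]{Li25}, have $c=0$ in Theorem \ref{thm:main}. Our main concern is positive codimension.
\item The constructions in \cite{Li26,LLL26,CF26} apply to every smooth $X\subset\bP^N$, but only at large volume. For threefolds, \cite{CF26} obtains from them a weak form of \eqref{eq:bmt} at large volume; see also \cite{OAI26}. Li, Liu, Perry and Zhao \cite{LLPZ26} prove \eqref{eq:bmt} for all $\alpha$ on every threefold, with an error term $\mathsf C(X,H)\sqrt{\Delta_H(E)}$, where $\Delta_H$ is the discriminant. Corollary \ref{cor:bmt} removes the error term for complete intersections.
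\item Conjecture \ref{conj} is false for general $(X,H)$. The blow-up of $\bP^3$ at a point violates \eqref{eq:bmt} \cite{Sch17}, and hence the conjecture, by Proposition \ref{prop:bmt}. This threefold is the zero locus of a section of $\cO(1)\boxtimes T_{\bP^2}(-1)$ on $\bP^3\times\bP^2$, polarized by $\cO(1,1)$. So the sum of line bundles in Theorem \ref{thm:main} cannot be replaced by an arbitrary globally generated bundle. We do not decide whether the conjecture passes from an arbitrary polarized variety to its hypersurfaces.
\end{enumerate}
\end{Rem}

\subsection{Extracting roots of the equations}
Restriction to a divisor $\{s=0\}$ works when the degree of $s$ is small compared with the volume. We pull back by the $q$-th power map of the ambient space, where $q$ is a large power of $2$. This multiplies both the volume and the degree by $q$. We then adjoin a $q$-th root $v$ of the new equation. The equation $v=0$ has bounded degree, so restriction becomes possible.

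The problem is therefore to lift stability conditions to a tower of double covers with no loss of volume. Such a tower degenerates to the algebra $\cO[w_1,\dots,w_r]/(w_1^2,\dots,w_r^2)$. Koszul complexes embed its graded modules with degrees in a box into the equivariant sheaves on a product with $(\bP^k)^r$. The key point, Proposition \ref{prop:window}, is that the image is closed under Harder--Narasimhan filtrations at every volume. Letting $k\to\infty$ gives stability conditions that are invariant under shifts of the grading, and these deform to the tower.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} collects the results that we use. Section \ref{sec:proj} attaches stability conditions on products of projective spaces to stable polynomials. Section \ref{sec:graded} treats the degenerate algebra, and Section \ref{sec:langton} its deformation. Theorem \ref{thm:main} is proved in Section \ref{sec:ci}, and Corollary \ref{cor:bmt} in Section \ref{sec:3fold}.

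\section{Notions and known results}\label{sec:prelim}

All stability conditions satisfy the support property. For $\sigma=(\cP,Z)$, we write $\phi^\pm_\sigma(E)$ for the extreme phases of the Harder--Narasimhan (HN) factors of $E$, and $m_\sigma(E)$ for its mass. The distance between slicings is denoted by $d(\sigma,\tau)$. For a linear form $W$ on the lattice, put
\[
\|W\|_\sigma\coloneqq\sup\{|W(E)|/|Z(E)|: E\text{ is $\sigma$-semistable}\}.
\]
The masses of nonzero objects are bounded below by a positive constant. Semistable objects of bounded mass have finitely many classes.

Following \cite{Li25,Li26}, we say that $\sigma$ has the \emph{Bayer property} for a line bundle $L$ if $\cP(\leq\theta)\otimes L^{-1}\subset\cP(\leq\theta)$ for all $\theta$. Equivalently, $\cP(\geq\theta)\otimes L\subset\cP(\geq\theta)$ for all $\theta$.

We use the following facts.
\begin{enumerate}[(F1)]
\item Two stability conditions with the same central charge and $d<1$ are equal \cite[Lemma 6.4]{Bri07}. Hence two continuous families over a connected space with the same central charges are equal if they agree at one point.
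\item Let $Q$ be a quadratic form giving the support property for $\sigma$. Every path of central charges starting at $Z_\sigma$, on whose kernels $Q$ is negative definite, lifts to a path starting at $\sigma$. The form $Q$ gives the support property along the lift \cite[Proposition A.5]{BMS16}.
\item Mass is subadditive in distinguished triangles \cite[Proposition 3.3]{Ike21}.
\item If $\sigma_t$, $t\in[0,1]$, is a smooth path and $\kappa=\int\|\dot Z_t\|_{\sigma_t}dt$, then $d(\sigma_0,\sigma_1)\leq\kappa/\pi$ and $m_{\sigma_1}\leq e^\kappa m_{\sigma_0}$ \cite[Lemma 2.5]{CF26}.
\item A numerical stability condition on a smooth projective variety is invariant under $\Pic^0$ and under connected groups of automorphisms \cite[Theorem 3.5.1]{Pol07}.
\item Let $L$ be very ample on a connected smooth projective variety. If $\sigma$ has the Bayer property for $L$ and $d(\sigma,\sigma\otimes L)<1$, then all skyscraper sheaves are stable of the same phase. Two such stability conditions with the same central charge differ by an even shift \cite[Corollary 6.10 and Proposition 1.15]{Li25}.
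\end{enumerate}

The next lemma is a form of \cite[Theorem 2.1.2]{Pol07}. We recall the argument because we apply it to graded modules.

\begin{Lem}\label{lem:induce}
Let $F$ be an exact faithful functor between categories of quasi-coherent, possibly graded, modules. Assume that $F$ commutes with direct sums and that $M$ is coherent if and only if $F(M)$ is. Assume that on unbounded derived categories $F$ has a left adjoint $F^L$ preserving bounded coherent complexes. Let $(\cP,Z)$ be a stability condition on the target with
\[
FF^L\cP(\geq\theta)\subset\cP(\geq\theta)\quad\text{for all }\theta.
\]
Then $(F^{-1}\cP,Z\circ F)$ is a stability condition on the source, and $F$ preserves HN filtrations.
\end{Lem}

\begin{proof}
The objects of $\cP(\geq\theta)$ and of $F^L\cP(\geq\theta)$ generate t-structures on the two unbounded derived categories \cite[Proposition 3.2]{AJS03}. The first restricts to $(\cP(\geq\theta),\cP(<\theta))$. The functor $F$ is right t-exact by assumption and left t-exact by adjunction, so it commutes with truncations. Truncations of bounded coherent complexes in the source are therefore bounded and coherent. Since $F$ is conservative, this gives both the HN filtrations and the Hom vanishing. The support property is inherited.
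\end{proof}

Let $f$ be a finite surjective morphism of smooth projective varieties and $F=f^*$. By adjunction, the assumption then reads $f^*f_*\cP(\leq\theta)\subset\cP(\leq\theta)$; see \cite[Proposition 3.4]{Li26}.

\section{Stable polynomials and products of projective spaces}\label{sec:proj}

\begin{Not}
Let $P=\prod_{b=1}^s\bP^{n_b}$. We consider polynomials $G(x_1,\dots,x_s)$ of degree at most $n_b$ in $x_b$. They correspond bijectively to linear forms $Z_G\colon K(P)\to\C$, by $Z_G(\cO(a))=G(a)$.

Let $\mathbb L=\{z\in\C:\Im z\leq0\}$. We call $G$ \emph{stable} if its multihomogenization has no zero on $(\mathbb L\cup\{\infty\})^s$. In that case we put
\[
\|\psi\|_G\coloneqq\sup_{\mathbb L^s}|\psi/G|=\sup_{\R^s}|\psi/G|.
\]
The two suprema agree by the maximum principle on the polydisc. Let $\cS(P)$ be the set of stable polynomials in which $\prod x_b^{n_b}$ has coefficient $1$.
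\end{Not}

The set $\cS(P)$ is open among monic polynomials. It is also connected. Indeed, put $G_T=\prod(x_b-iT)^{n_b}$. For $G\in\cS(P)$, the translates $G(x_1-iT,\dots,x_s-iT)$ with $T\geq0$ are stable. Their distance from $G_T$ in the norm $\|\cdot\|_{G_T}$ tends to zero as $T\to\infty$.

\begin{Thm}\label{thm:proj}
There is a continuous family of stability conditions $\sigma_G$ on $P$, for $G\in\cS(P)$, with central charges $Z_G$ and with skyscraper sheaves of phase $0$. It has the following properties.
\begin{enumerate}[(1)]
\item $\|Z_\psi\|_{\sigma_G}\leq\|\psi\|_G$ for every $\psi$.
\item $\sigma_G\otimes\cO(a)=\sigma_{G(x-a)}$, and $\sigma_G$ has the Bayer property for every nef line bundle.
\item Suppose that $P=P'\times P''$, where $P'$ may be a point. Let $G'\in\cS(P')$ be proportional to $G(x',0)$. Then there is $\theta_0\in\R$ with $\cP_{\sigma_{G'}}(\theta)\boxtimes\cO_{P''}\subset\cP_{\sigma_G}(\theta+\theta_0)$ for all $\theta$.
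\end{enumerate}
\end{Thm}

The proof uses Li's descent from products of elliptic curves \cite{Li26}, which is applied to products of projective spaces in \cite{GRRZ26}. A special case of (1) is \cite[Lemma 2.2]{CF26}, which rests on an inequality of Liu \cite{Liu21}.

\subsection{Products of elliptic curves}
Let $C$ be an elliptic curve and let $H_1,\dots,H_M$ be fibres of the projections of $C^M$. Taking rank and degree in each factor defines $v\colon K(C^M)\to\Lambda=(\Z^2)^{\otimes M}$. A box product of line bundles of degrees $x_l$ has class $\bigotimes_l(1,x_l)$. So linear forms on $\Lambda$ are multi-affine polynomials. The following is known \cite{Liu21,FLZ22,LMP25}; see \cite[Theorems 5.1, 5.2 and Lemma 2.3]{Li26}.
\begin{itemize}
\item There is a stability condition with respect to $\Lambda$ with central charge $\prod(x_l-i)$.
\item For every stability condition with respect to $\Lambda$, skyscraper sheaves are stable of one phase. This phase and the central charge determine the stability condition.
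\item Every such stability condition has the Bayer property for each $\cO(H_l)$.
\end{itemize}

\begin{Lem}\label{lem:pure}
Let $\sigma=(\cP,Z)$ be a stability condition on $C^M$ with respect to $\Lambda$, and let $\|\cdot\|$ be a Euclidean norm on $\Lambda_\R$. Let $\kappa$ be the supremum of $\|v(E)\|/|Z(E)|$ over semistable objects. Then $\kappa=\|u\|/|Z(u)|$ for some pure tensor $u\in\Lambda_\R$.
\end{Lem}

\begin{proof}
The form $Q=\kappa^2|Z|^2-\|\cdot\|^2$ gives the support property for $\sigma$. There is a limit $u$ of classes $v(E)/\|v(E)\|$ of semistable objects with $Q(u)=0$. We show that $u$ is pure.

Fix one factor of $C^M$. Twisting by $\cO(\pm H_l)$, and pull-back and push-forward under multiplication by $m$ on this factor, act on its rank and degree by
\[
(r,d)\mapsto(r,d\pm r),\qquad (r,m^2d),\qquad (m^2r,d).
\]
Each of these functors sends the slices of any stability condition into the slices of another one. For the last two this follows from Lemma \ref{lem:induce} and (F5). Indeed, $[m]_*[m]^*E$ is a sum of twists of $E$ by elements of $\Pic^0$, and $[m]^*[m]_*E$ is a sum of translates of $E$.

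Up to positive scalars, compositions of these functors realize every $\gamma\colon(r,d)\mapsto(r,ad+br)$ with $b\in\Q$ and $a$ a nonzero rational square. After rescaling, the resulting stability condition $\gamma\sigma$ has central charge $Z\circ\gamma^{-1}$, and the phase of points is unchanged. By uniqueness, $\gamma\sigma$ is a small deformation of $\sigma$ when $\gamma$ is close to $1$. So (F2) gives $Q(\gamma v(E))\geq0$ for all these $\gamma$ and all $\sigma$-semistable $E$.

By continuity and homogeneity, $Q(\gamma u)\geq0$ for all real lower triangular matrices $\gamma$ near $1$. Write $u=(u',u'')$ with respect to the chosen factor. The vectors $\gamma u$ fill a neighbourhood of $u$ in
\[
U=\mathrm{span}\{(u',0),\ (0,u'),\ (0,u'')\}.
\]
As $Q(u)=0$, the form $Q|_U$ is positive semidefinite. Therefore $U\cap\ker Z=0$ and $\dim U\leq2$. Thus $u'$ and $u''$ are linearly dependent. This holds for every factor, so $u$ is pure.
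\end{proof}

\subsection{Descent}
\begin{proof}[Proof of Theorem \ref{thm:proj}]
\textbf{Step 1}: We prove the analogous statement on $C^M$, for multi-affine $G$.

A stable $G$ vanishes on no nonzero real pure tensor. By Lemma \ref{lem:pure}, the constant $\kappa$ therefore stays bounded along any partial lift of a path of monic stable polynomials. So the whole path lifts by (F2). The phase of points is constant along the lift. By uniqueness we obtain a well-defined continuous family $\sigma_G$ satisfying $\sigma_G\otimes\cO(\sum a_lH_l)=\sigma_{G(x-a)}$. To obtain (1), apply Lemma \ref{lem:pure} to the norm $(|Z_\psi|^2+\epsilon\|\cdot\|^2)^{1/2}$ and let $\epsilon\to0$.

For (3), write $C^M=C^{M'}\times C^{M''}$. The Fourier--Mukai transform in the second factor acts on $\Lambda$. Up to shift, it turns $F\mapsto F\boxtimes\cO$ into the push-forward $\iota_*$ from $C^{M'}\times\{0\}$. The object $\iota_*\iota^*E$ is obtained from $E$ by repeatedly taking cones of maps $E'\to E'(H_l)$. By the Bayer property, this preserves $\cP(\geq\theta)$. Lemma \ref{lem:induce} gives a stability condition on $C^{M'}$ with central charge $G(x',0)$. By uniqueness it is a rotation of $\sigma_{G'}$, up to scaling.

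\smallskip
\noindent\textbf{Step 2}: Let $M=\dim P$, and let $\varpi\colon C^M\to(\bP^1)^M\to P$ be the quotient by $\prod_b(\Z/2)^{n_b}\rtimes S_{n_b}$.

Let $\tilde G$ be the multi-affine polynomial which is symmetric in each block of $n_b$ variables and restricts to $2^MG(x/2)$ on the diagonals. By the Grace--Walsh--Szeg\H{o} theorem for the closed disc \cite{RS02}, $\tilde G$ is stable when $G$ is. Applying this to $zG-\psi$ for $|z|>\|\psi\|_G$ gives $\|\tilde\psi\|_{\tilde G}\leq\|\psi\|_G$.

By uniqueness, $\sigma_{\tilde G}$ is invariant under the group. Factor $\varpi$ into double covers, followed by the quotients by one $S_{n_b}$ at a time. For each of these maps $f$, the object $f^*f_*E$ is an iterated extension of objects $w^*E\otimes L^{-1}$. Here $w$ is a deck transformation and $L$ is a box product of nef line bundles on the curve factors. For the symmetric groups, this is \cite[Corollary 4.2]{Li26}. The Bayer property and the invariance are inherited at each stage, so Lemma \ref{lem:induce} applies each time, as in \cite[Theorem 6.3]{Li26}.

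We obtain a stability condition on $P$ with central charge $Z_{\tilde G}\circ\varpi^*=2^MZ_G$. Rescale it by $2^{-M}$. Properties (1)--(3) follow from Step 1.
\end{proof}

\begin{Lem}\label{lem:length}
For each $G\in\cS(P)$ there is a constant $\kappa$ with the following property. Every nonzero $F\in\Db(P)$ is an iterated extension of at most $\kappa\, m_{\sigma_G}(F)$ objects $\cO(-a)[l]$, where $0\leq a_b\leq n_b$ and $\phi^-_{\sigma_G}(F)-\kappa\leq l\leq\phi^+_{\sigma_G}(F)+\kappa$.
\end{Lem}

\begin{proof}
By (F4) it suffices to treat one polynomial. Take $G=\prod_b\prod_{l=0}^{n_b-1}(x_b+l+\frac12-i\epsilon)$. By Theorem \ref{thm:proj}.(2) and (3), line bundles are semistable throughout the family. So $\phi(\cO(-a))-\phi(\cO)$ is the variation of $\frac1\pi\arg G$ along the segment from $0$ to $-a$. This tends to $-\sum a_b$ as $\epsilon\to0$.

For small $\epsilon$, the objects $\cO(-a)[\sum a_b]$ therefore have phases in an interval of length $\frac12$. They form a full Ext-exceptional collection, so their extension closure is a heart \cite[Lemma 3.14]{Mac07}. This heart is contained in some $\cP((\theta,\theta+1])$, hence equal to it. The length of an object in it is at most a constant times $|Z_G|$. Now apply this to the HN factors of $F$.
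\end{proof}

\section{Square-zero thickenings}\label{sec:graded}

Fix $P$ as above and nef line bundles $L_\nu=\cO(\ell_\nu)$ for $1\leq\nu\leq r$. For $j\in\Z^r$ write $L^j=\bigotimes L_\nu^{j_\nu}$, and put $\one=(1,\dots,1)$. Consider the commutative $\Z^r$-graded algebra and the class
\[
B\coloneqq\bigotimes_\nu(\cO_P\oplus L_\nu^{-1}w_\nu),\quad w_\nu^2=0,\ \deg w_\nu=e_\nu;\qquad
\mu\coloneqq\prod_\nu\frac{2}{1+[L_\nu^{-1}]}\in K(P)_\Q .
\]
For a graded sheaf of algebras $B'$ on $P$, we denote by $\Db(B')$ the bounded derived category of coherent \emph{graded} modules. We write $E_j$ for the part of $E$ of degree $j$, and $\langle j\rangle$ for the functor raising degrees by $j$. If $B'$ is finite over $\cO_P$, we put $[E]=\sum_j[E_j]\in K(P)$.

\begin{Def}\label{def:good}
Let $B'$ be finite over $\cO_P$. A \emph{good family} on $\Db(B')$ is a family of stability conditions $\tau_G$, for $G\in\cS(P)$, with respect to $K(P)$ and with central charges $E\mapsto Z_G(\mu[E])$, such that:
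\begin{enumerate}[(a)]
\item $d(\tau_{G_0},\tau_{G_1})\leq\frac1\pi\int_0^1\|\dot G_t\|_{G_t}dt$ for every smooth path $G_t$;
\item $\tau_G\otimes\cO(a)=\tau_{G(x-a)}$, and $\tau_G$ has the Bayer property for nef line bundles on $P$;
\item $\tau_G$ is invariant under all shifts of the grading.
\end{enumerate}
\end{Def}

\begin{Thm}\label{thm:graded}
The category $\cC\coloneqq\Db(B)$ carries a good family.
\end{Thm}

We regard $F\in\Db(P)$ as an object of $\cC$ of degree $0$. Every $E\in\cC$ is an iterated extension of the objects $E_j\langle j\rangle$. The minimal free resolution gives
\begin{equation}\label{eq:ext}
\Ext^l_\cC(F\langle j\rangle,F'\langle j'\rangle)=\Ext_P^{\,l-\sum_\nu(j'_\nu-j_\nu)}(F\otimes L^j,F'\otimes L^{j'})
\end{equation}
if $j'_\nu\geq j_\nu$ for all $\nu$. Otherwise the left side is zero.

\subsection{The Koszul functor}
Let $k=2h\geq\dim P$. Let $\cC_h$ be the bounded derived category of coherent modules with degrees in $[-h,h]^r$. It is a full subcategory of $\cC$, since the same resolution, truncated, gives \eqref{eq:ext} in $\cC_h$. For $j$ in this box, the functor $E\mapsto E_j$ on $\cC_h$ has a left adjoint $\mathsf P_j$ and a right adjoint $\mathsf I_j$. They are the truncations to the box of induced modules generated in degrees $j$ and $j-\one$, respectively.

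Put $V=H^0(\bP^k,\cO(1))$, $\widehat P=P\times(\bP^k)^r$ and $\Gamma=\mathrm{PGL}(V)^r$. Consider
\[
K=\bigoplus_{p=0}^{k+1}K_p,\qquad K_p=\textstyle\bigwedge^pV\otimes\cO(-p)\quad\text{in degree }h+1-p.
\]
Let $w$ act on $K$ by the Koszul differential. Since the Koszul complex is exact, $K$ is locally free over $\cO_{\bP^k}[w]/(w^2)$. For a graded $B$-module $M$, the sum $\bigoplus M_j\otimes L^j$ is a module over $W=\C[w_1,\dots,w_r]/(w_1^2,\dots,w_r^2)$. Define
\[
\Phi(M)\coloneqq\Big(\big(\textstyle\bigoplus_jM_j\otimes L^j\big)\boxtimes_WK^{\boxtimes r}\Big)_0 .
\]
This is an exact functor to $\Gamma$-equivariant coherent sheaves on $\widehat P$. It kills modules concentrated outside the box. For $j$ in the box and $p_\nu=h+j_\nu$, we have
\begin{equation}\label{eq:phi}
\begin{gathered}
\Phi(F\langle j\rangle)=(F\otimes L^j)\boxtimes(\boxtimes_\nu\,\Omega^{p_\nu}),\\
\Phi(\mathsf P_jF)=(F\otimes L^j)\boxtimes(\boxtimes_\nu K_{p_\nu+1}),\qquad
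\Phi(\mathsf I_jF)=(F\otimes L^j)\boxtimes(\boxtimes_\nu K_{p_\nu}).
\end{gathered}
\end{equation}
The functor is a variant of the BGG correspondence \cite{BGG78}. For slope stability, quiver sheaves are encoded as equivariant sheaves in a similar way in the dimensional reduction of \cite{AG03}.

\begin{Lem}\label{lem:ff}
The functor $\Phi\colon\cC_h\to\Db([\widehat P/\Gamma])$ is fully faithful. In particular, it is faithful as a functor to $\Db(\widehat P)$.
\end{Lem}

\begin{proof}
It suffices to consider maps from $\mathsf P_jF$ to shifts of $F'\langle j'\rangle$. Let $0\leq p,p'\leq k$. By Bott's theorem, $\Omega^{p'}(p+1)$ has no higher cohomology. Its space of sections is the irreducible representation of shape $(p+1-p',1^{p'})$ if $p\geq p'$, and is zero otherwise. So $\Ext^*(K_{p+1},\Omega^{p'})^{\mathrm{PGL}(V)}$ vanishes for $p\neq p'$, and is spanned by the natural surjection for $p=p'$. The first claim follows from the K\"unneth formula. The second holds because $\Gamma$ is reductive.
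\end{proof}

\begin{Prop}\label{prop:window}
Let $\sigma=(\cP,Z)$ be a stability condition on $\widehat P$ with the Bayer property for the hyperplane bundle of each factor $\bP^k$. Then $(\Phi^{-1}\cP,Z\circ\Phi)$ is a stability condition on $\cC_h$, and $\Phi$ preserves HN filtrations.
\end{Prop}

\begin{proof}
The Hom vanishing follows from Lemma \ref{lem:ff}, and the support property is inherited. Let $E\in\cC_h$ and $\theta\in\R$. We must show that the triangle
\begin{equation}\label{eq:trunc}
E^+\to\Phi(E)\to E^-,\qquad E^+\in\cP(>\theta),\quad E^-\in\cP(\leq\theta),
\end{equation}
comes from $\cC_h$.

\smallskip
\noindent\textbf{Step 1}: The triangle \eqref{eq:trunc} lifts to $\Db([\widehat P/\Gamma])$.

Let $F^+$ and $F^-$ be perfect complexes on $\Gamma^l\times\widehat P$ whose fibres over all closed points of $\Gamma^l$ lie in $\cP(>\theta)$ and $\cP(\leq\theta)$, respectively. The push-forward of $R\mathcal Hom(F^+,F^-)$ to the affine variety $\Gamma^l$ is perfect, and its fibres lie in positive degrees. Hence $\Ext^{\leq0}(F^+,F^-)=0$. So a decomposition $F^+\to F\to F^-$ of this kind, if it exists, is unique up to a contractible choice.

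The pull-back of $\Phi(E)$ to $\Gamma^l\times\widehat P$ has such a decomposition, namely the pull-back of \eqref{eq:trunc}. By (F5), the structure maps of the simplicial scheme $\Gamma^\bullet\times\widehat P$ preserve the two conditions on fibres. The claim follows by descent for the $\infty$-categories of perfect complexes.

\smallskip
\noindent\textbf{Step 2}: Let $\iota\colon D\hookrightarrow\widehat P$ be the preimage of a coordinate hyperplane in one factor $\bP^k$. Let $\mathbb G_m\subset\Gamma$ scale this coordinate, with weight $1$ on the conormal bundle. We claim that $\iota^*E^+$ has only the weights $0$ and $1$.

The group $\mathbb G_m$ acts trivially on $D$, so equivariant complexes on $D$ split according to weights. The bundles $\iota^*\Omega^p$ have only the weights $0$ and $1$, and hence so does $\iota^*\Phi(E)$. Let $T$ be the summand of $\iota^*E^+$ of some other weight. Then $T$ is also a summand of $\iota^*E^-[-1]$. The triangle
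\[
E^-[-1]\to\iota_*\iota^*E^-[-1]\to E^-(-D)
\]
and the Bayer property show that $\iota_*T\in\cP(\leq\theta)$. Therefore
\[
\Hom(\iota^*E^+,T)=\Hom(E^+,\iota_*T)=0.
\]
Since $T$ is a summand of $\iota^*E^+$, it is zero.

\smallskip
\noindent\textbf{Step 3}: Let $o\in(\bP^k)^r$ be a coordinate point. Restriction to $P\times\{o\}$ is an exact equivalence from $\Gamma$-equivariant sheaves on $\widehat P$ to sheaves on $P$ with an action of the stabilizer. Every such sheaf has a finite filtration with quotients $F\otimes\rho$, where $\rho$ is an irreducible representation of the Levi factor $\mathrm{GL}_k^r$. Here each $\mathrm{GL}_k$ is the general linear group of the corresponding cotangent space.

Apply Step 2 to all coordinate hyperplanes through $o$. It shows that, for the cohomology sheaves of $E^+$, all weights of each $\rho$ have entries in $\{0,1\}$. So $\rho$ is a tensor product of exterior powers of the cotangent spaces. Thus $E^+$ is an iterated extension of shifts of sheaves $F\boxtimes(\boxtimes_\nu\Omega^{p_\nu})$. By \eqref{eq:phi} and Lemma \ref{lem:ff}, the object $E^+$ and the triangle \eqref{eq:trunc} come from $\cC_h$.
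\end{proof}

\subsection{Approximating stability conditions}
For $R>0$ and a polynomial $G$ for $P$, put
\[
G^R(x,y)\coloneqq\prod_\nu\Big(1+\frac{iy_\nu}{R}\Big)^k\cdot G\Big(x+\sum_\nu\frac{y_\nu}{1+iy_\nu/R}\,\ell_\nu\Big).
\]
This is a polynomial for $\widehat P$. The map $y\mapsto y/(1+iy/R)$ sends $\mathbb L\cup\{\infty\}$ into $\mathbb L$. Hence $G^R$ is stable when $G$ is, and $\|\psi^R\|_{G^R}\leq\|\psi\|_G$. Moreover, $G^R(x,0)=G(x)$.

For $G\in\cS(P)$, Theorem \ref{thm:proj} gives, after rotating and scaling, a stability condition $\hat\sigma_G$ on $\widehat P$ with central charge $Z_{G^R}$ and
\begin{equation}\label{eq:box}
\cP_{\sigma_G}(\theta)\boxtimes\cO\subset\cP_{\hat\sigma_G}(\theta)\quad\text{for all }\theta.
\end{equation}
It depends continuously on $G$. Put $\Psi=\Phi\otimes\cO_{(\bP^k)^r}((h+1)\one)$. Proposition \ref{prop:window}, applied to a twist of $\hat\sigma_G$, gives a stability condition
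\[
\tau^h_G\coloneqq\big(\Psi^{-1}\cP_{\hat\sigma_G},\ Z^h_G\big),\qquad Z_G^h\coloneqq\tbinom kh^{-r}Z_{G^R}\circ\Psi,
\]
on $\cC_h$. By Theorem \ref{thm:proj} and (F4), this family satisfies (a) and (b) of Definition \ref{def:good}. For fixed $G$ and $G'$, the masses for $\tau^h_G$ and $\tau^h_{G'}$ are comparable by a factor independent of $h$ and $R$.

We now compute the central charge. With $p_\nu=h+j_\nu$, write
\[
Z^h_G(E)=\sum_jc^h_j\,Z^h_{G,j}(E_j),\qquad c^h_j\coloneqq\prod_\nu\tbinom{k}{p_\nu}\big/\tbinom kh\in(0,1].
\]
The Koszul resolution gives
\[
[\Omega^p(p)]=\sum_{l=0}^p\tbinom{k+1}{l}(-[\cO(1)])^{p-l}=\sum_{l=0}^p\tbinom{k-l}{p-l}(1-[\cO(1)])^l .
\]
Both sums are the coefficient of $t^p$ in $(1+t)^{k+1}/(1+t[\cO(1)])$. As $R\to\infty$, we have $Z_{G^R}(F\boxtimes\cO(y))\to Z_G(F\otimes L^y)$ for each $y\in\Z^r$. By \eqref{eq:phi}, it follows that
\begin{equation}\label{eq:muh}
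Z^h_{G,j}\longrightarrow Z_G(\mu^h_j\cdot-),\qquad
\mu^h_j\coloneqq\prod_\nu\Big([L_\nu]\sum_{l=0}^{p_\nu}\frac{\binom{k-l}{p_\nu-l}}{\binom{k}{p_\nu}}(1-[L_\nu])^l\Big).
\end{equation}
Only the terms with $l\leq\dim P$ are nonzero. The ratios of binomial coefficients lie in $[0,1]$ and equal $1$ for $l=0$. For fixed $j$, they tend to $2^{-l}$ as $h\to\infty$. So for fixed $j$ we have
\begin{equation}\label{eq:lim}
c^h_j\to1\quad\text{and}\quad\mu^h_j\to\mu\qquad(h\to\infty).
\end{equation}

Next we fix a base point and the parameter $R$. Let $G_*=\prod(x_b-iT)^{n_b}$ and $\sigma_*=\sigma_{G_*}$. All derivatives of $G_*$ of positive order have norm $O(1/T)$ for $\|\cdot\|_{G_*}$. By Theorem \ref{thm:proj} and (F4), we can fix $T$ so that
\[
d(\sigma_*,\sigma_*\otimes L^{\one})<\tfrac1{20},\qquad \|Z_{G_*}(\mu^h_j\cdot-)-Z_{G_*}\|_{\sigma_*}<\tfrac1{20}\quad\text{for all }h,j.
\]

Put $\cM^j=L^j\boxtimes\cO(-j)$. Twisting by $\cM^{e_\nu}$ translates $G_*^R$ in the direction $(\ell_\nu,-e_\nu)$. At a real point $(x,y)$, put $\eta=|y_\nu|/\sqrt{R^2+y_\nu^2}$. Then
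\[
|1-(1+iy_\nu/R)^{-2}|\leq2\eta,\qquad\Im\frac{y_\nu}{1+iy_\nu/R}=-R\eta^2.
\]
So the logarithmic derivative of $G_*^R$ in this direction has absolute value at most
\[
\frac kR+2\eta\sum_b\frac{n_b\ell_{\nu,b}}{T+R\eta^2\ell_{\nu,b}}\leq\frac kR+\sum_bn_b\sqrt{\frac{\ell_{\nu,b}}{TR}} .
\]
This tends to zero as $R\to\infty$. We can therefore choose $R=R(h)$ so large that:
\begin{enumerate}[(R1)]
\item $d(\hat\sigma_{G_*},\hat\sigma_{G_*}\otimes\cM^j)<\frac1{20}$ for all $j\in[-h-1,h]^r$;
\item $\|Z^h_{G_*,j}-Z_{G_*}\|_{\sigma_*}<\frac1{10}$ for all $j\in[-h,h]^r$;
\item each linear map $G\mapsto Z^h_{G,j}$ is within $1/h$ of its limit \eqref{eq:muh}, in a fixed norm.
\end{enumerate}

\begin{Lem}\label{lem:compare}
Let $\tau=\tau^h_{G_*}$ and $0\neq E\in\cC_h$. Put $|E|=\bigoplus_jE_j\in\Db(P)$. Then
\[
\big|\phi^\pm_\tau(E)-\phi^\pm_{\sigma_*}(|E|)\big|\leq\tfrac1{10},\qquad
\tfrac12\sum_jc^h_j\,m_{\sigma_*}(E_j)\leq m_\tau(E)\leq2\sum_jm_{\sigma_*}(E_j).
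\]
\end{Lem}

\begin{proof}
By \eqref{eq:phi}, the objects $\Psi(\mathsf P_jF)$ and $\Psi(\mathsf I_jF)$ are direct sums of copies of $(F\boxtimes\cO)\otimes\cM^j$ and $((F\otimes L^\one)\boxtimes\cO)\otimes\cM^{j-\one}$, respectively. Let $F$ be $\sigma_*$-semistable. By \eqref{eq:box} and (R1), the $\tau$-phases of $\mathsf P_jF$ and $\mathsf I_jF$ are within $\frac1{10}$ of the phase of $F$. By adjunction,
\begin{equation}\label{eq:amp}
\phi^-_\tau(E)-\tfrac1{10}\leq\phi^-_{\sigma_*}(|E|)\leq\phi^+_{\sigma_*}(|E|)\leq\phi^+_\tau(E)+\tfrac1{10}.
\end{equation}
Let $E'\to E\to E''$ be the triangle given by the first HN factor $E'$, of phase $\theta$. By \eqref{eq:amp}, the phases of $|E'|$ are at least $\theta-\frac1{10}$, and those of $|E''|[-1]$ are at most $\theta-\frac9{10}$. So the map $|E'|\to|E|$ is nonzero, and $\phi^+_{\sigma_*}(|E|)\geq\theta-\frac1{10}$. The argument for $\phi^-$ is dual.

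Suppose that $E$ is $\tau$-semistable of phase $\theta$. Then \eqref{eq:amp} and (R2) give
\[
m_\tau(E)=\sum_jc^h_j\Re\big(e^{-i\pi\theta}Z^h_{G_*,j}(E_j)\big)\geq\big(\cos\tfrac\pi{10}-\tfrac1{10}\big)\sum_jc^h_j\,m_{\sigma_*}(E_j).
\]
The lower bound for general $E$ follows from (F3). For the upper bound, (F3) reduces us to $E=F\langle j\rangle$ with $F$ semistable. The $\tau$-phases of this object are within $\frac1{10}$ of the phase of $F$. So its mass is at most $\frac{11}{10}|Z_{G_*}(F)|/\cos\frac\pi{10}$.
\end{proof}

\subsection{Passing to the limit}
Call a collection of objects of $\cC$ \emph{bounded} if each is an iterated extension of a bounded number of objects from one finite set.

\begin{Lem}\label{lem:bounded}
Fix $G\in\cS(P)$ and a bounded sequence $E^h\in\cC_h$. For $h\gg0$, the HN filtrations of $E^h$ with respect to $\tau^h_G$ have bounded length, and their terms form a bounded collection.
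\end{Lem}

\begin{proof}
Compare $G$ with $G_*$ and use Lemma \ref{lem:compare}. This shows that the phases and masses of $E^h$ are bounded. Let $F\to E^h$ be a term of the HN filtration. The phases and the mass of $F$ are then bounded as well. Applying Lemma \ref{lem:compare} again, we find that the $\sigma_*$-phases of the $F_j$ and the sum $\sum_jc^h_jm_{\sigma_*}(F_j)$ are bounded, independently of $h$ and $F$.

\smallskip
\noindent\textit{Claim}: The degrees $j$ with $F_j\neq0$ lie in a fixed box.

By Lemma \ref{lem:length}, the $F_j$ and $E^h_j$ have cohomology in a fixed range. By \eqref{eq:ext}, there is a number $N_0$ with the following property. Between any two of the objects $F_j\langle j\rangle$ and $E^h_j\langle j\rangle$ whose degrees differ by at least $N_0$ in the maximum norm, $\Hom$ and $\Ext^1$ vanish.

By \eqref{eq:lim} and the mass bound, there is a number $N_1$ such that any given box contains at most $N_1$ degrees of $F$ once $h$ is large. Suppose that the degrees of all $E^h$ satisfy $\|j\|_\infty\leq N_2$. For large $h$, one of the shells
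\[
N_2+lN_0<\|j\|_\infty\leq N_2+(l+1)N_0,\qquad 0\leq l\leq N_1,
\]
contains no degree of $F$. The vanishing of $\Ext^1$ in both directions gives $F=F'\oplus F''$, with $F'$ inside this shell and $F''$ outside it. Since $F$ is a truncation of $E^h$ and $F''$ is a summand of $F$, we have
\[
\Hom(F'',F)=\Hom(F'',E^h)=0.
\]
So $F''=0$, which proves the claim.

\smallskip
On this fixed box we have $c_j^h\geq\frac12$ for large $h$. Lemma \ref{lem:length} now shows that the objects $F$ form a bounded collection. Each HN factor has degrees in the same box. By Lemma \ref{lem:compare} its mass is bounded below, so the length is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graded}]
Fix a non-principal ultrafilter $\omega$ on the positive integers. Let $\cC^\omega$ be the category of bounded sequences $E=(E^h)$, in which $\Hom(E,F)$ is the ultraproduct of the spaces $\Hom(E^h,F^h)$. Its triangles are defined termwise.

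This is the category $\cC$ formed over the ultrapower field $\C^\omega$. Indeed, each $\cC_l$ has the tilting object $\bigoplus_{j,a}\mathsf P_j\cO(-a)$, with $0\leq a_b\leq n_b$. So $\cC_l$ is the homotopy category of bounded complexes of finitely generated projectives over a finite-dimensional algebra defined over $\Q$. A sequence is bounded exactly when it lies in some $\cC_l$ and is represented by complexes of bounded size and amplitude. Differentials, chain maps and homotopies of such complexes are finite matrices, and their ultraproducts are the corresponding data over $\C^\omega$. The inclusions among the $\cC_l$, the twists by $\cO(a)$ and the grading shifts are given by perfect bimodules defined over $\Q$. They are therefore compatible with this identification.

The field $\C^\omega$ is algebraically closed of characteristic zero and has the cardinality of the continuum. It is therefore isomorphic to $\C$. So it suffices to construct a good family on $\cC^\omega$.

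For $0\neq E\in\cC^\omega$, put
\[
\phi^\pm_G(E)\coloneqq\lim_\omega\phi^\pm_{\tau^h_G}(E^h),\qquad
\cP_G(\theta)\coloneqq\{E:\phi^+_G(E)=\phi^-_G(E)=\theta\}\cup\{0\}.
\]
These subcategories are closed under extensions and satisfy the Hom vanishing. By Lemma \ref{lem:bounded}, the HN filtrations of the $E^h$ define a finite filtration of $E$. Its factors lie in subcategories $\cP_G(\theta)$ with weakly decreasing $\theta$. Merging factors of equal phase gives an HN filtration. So $\cP_G$ is a slicing, with extreme phases $\phi^\pm_G$.

By (R3) and \eqref{eq:lim}, we have $\lim_\omega Z^h_G(E^h)=Z_G(\mu[E])$. For $0\neq E\in\cP_G(\theta)$, this number equals $e^{i\pi\theta}\lim_\omega m_{\tau^h_G}(E^h)$. By Lemma \ref{lem:compare}, the last limit is at least a constant, depending only on $G$, times $\lim_\omega\sum_jm_{\sigma_*}(E^h_j)$. So it is positive, and at least a constant times $\|[E]\|$. We obtain a stability condition $\tau_G$. Properties (a) and (b) pass to the limit.

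It remains to prove (c). The complex $|E|$ does not change under $\langle j\rangle$. So Lemma \ref{lem:compare} gives $d(\tau_{G_*},\tau_{G_*}\langle j\rangle)\leq\frac15$. The central charges agree, so (F1) gives $\tau_G=\tau_G\langle j\rangle$, first for $G=G_*$ and then for all $G$.
\end{proof}

\section{Deformation to root covers}\label{sec:langton}

Let $\mathcal N_1,\dots,\mathcal N_c$ be nef line bundles on $P$. Let $q=2^e$ and $s_u\in H^0(P,\mathcal N_u^q)$. Consider the $(\Z/q)^c$-graded algebra
\begin{equation}\label{eq:root}
\cB\coloneqq\mathrm{Sym}\big(\textstyle\bigoplus_u\mathcal N_u^{-1}v_u\big)\big/(v_1^q-s_1,\dots,v_c^q-s_c).
\end{equation}
We use the notation of Section \ref{sec:graded} with indices $\nu=(u,l)$, where $1\leq u\leq c$ and $0\leq l<e$, and with $L_{u,l}=\mathcal N_u^{2^l}$. The product defining $\mu$ telescopes:
\begin{equation}\label{eq:mutodd}
\ch(\mu)=\prod_u\frac{q\,(1-\ch\mathcal N_u^{-1})}{1-\ch\mathcal N_u^{-q}}=\prod_u\frac{\td(\mathcal N_u^q)}{\td(\mathcal N_u)}.
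\end{equation}
The middle expression is read as a power series in the classes $c_1(\mathcal N_u)$.

\begin{Thm}\label{thm:root}
The category $\Db(\cB)$ carries a good family.
\end{Thm}

The proof adapts Langton's algorithm \cite{Lan75}, in the graded form used by Simpson \cite{Sim10}. Other results on deforming stability conditions are announced in \cite{LMP25}.

\begin{proof}
Put $w_{u,e}=s_u$, of degree $e_{u,e}=0$, and put $\delta_{u,l}=2e_{u,l}-e_{u,l+1}$. For a set $J$ of indices, let $B_J$ be the algebra with generators $w_\nu$ and relations
\[
w_{u,l}^2=w_{u,l+1}\ \text{ if }(u,l)\in J,\qquad w_{u,l}^2=0\ \text{ otherwise}.
\]
It is graded by $\Z^r/\langle\delta_\nu:\nu\in J\rangle$. For empty $J$ this is $B$, and for the full set it is $\cB$. By Theorem \ref{thm:graded}, it suffices to pass from $B_J$ to $B_{J\cup\{\nu\}}$, where $\nu=(u,l)\notin J$.

Let $\cR$ be obtained by adjoining a variable $t$ of degree $\delta=\delta_\nu$ and replacing the relation $w_\nu^2=0$ by $w_\nu^2=tw_{u,l+1}$. It is locally free over $\cO_P[t]$, with the squarefree monomials as a basis. Setting $t=0$ and $t=1$ gives functors
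\[
\Db(\cR)\to\Db(B_J),\ E\mapsto\bar E,\qquad\Db(\cR)\to\Db(B_{J\cup\{\nu\}}),\ E\mapsto E^\circ,
\]
with $[\bar E]=[E^\circ]$ in $K(P)$. The second functor is the localization at $t$. So it is essentially surjective, and
\[
\Hom(E^\circ,F^\circ)=\varinjlim_m\Hom(E,F\langle-m\delta\rangle).
\]
The vectors $\delta_{\nu'}$ are linearly independent. Hence there is a homomorphism from the grading group of $\cR$ to $\Z$ that is positive on $\delta$. We call its value the \emph{weight}.

Let $\tau=(\cP,Z)$ be a member of a good family on $\Db(B_J)$. Define
\[
\cP^\circ(\theta)\coloneqq\{E^\circ:\bar E\in\cP(\theta)\}.
\]

\noindent\textbf{Step 1}: If $\phi^-(\bar E)>\phi^+(\bar F)$, then $\Hom(E^\circ,F^\circ)=0$.

By Definition \ref{def:good}.(c), the last term of the exact sequence
\[
\Hom(E,F\langle(m+1)\delta\rangle)\xrightarrow{\,t\,}\Hom(E,F\langle m\delta\rangle)\to\Hom(\bar E,\bar F\langle m\delta\rangle)
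\]
vanishes for every $m$. The middle term vanishes for $m\gg0$ for reasons of weight, because only finitely many terms of a locally free resolution of $E$ contribute to it. So it vanishes for all $m$.

\smallskip
\noindent\textbf{Step 2}: We modify an object $E^0\in\Db(\cR)$ without changing its localization.

Given $E^m$, let $S^m\to\bar E^m\to T^m$ be the triangle in which $S^m$ is the first HN factor. If $T^m=0$, we stop. Otherwise let $E^{m+1}$ be the fibre of $E^m\to T^m$. Applied to $T^m$ as an $\cR$-module, derived reduction modulo $t$ gives a triangle $T^m\langle\delta\rangle[1]\to\overline{T^m}\to T^m$. By the octahedral axiom we obtain a triangle
\begin{equation}\label{eq:langton}
T^m\langle\delta\rangle\to\bar E^{m+1}\to S^m.
\end{equation}
So $\phi^+(\bar E^m)$ and, by (F3), the mass of $\bar E^m$ do not increase. Likewise $\phi^-(\bar E^m)$ does not decrease.

Suppose that the process does not stop. The $S^m$ have finitely many classes and bounded phases, so their phase is eventually a constant $\theta$. Since $\Hom(\cP(\theta),T^m\langle\delta\rangle)=0$, the composition $S^{m+1}\to\bar E^{m+1}\to S^m$ is then injective in the finite length category $\cP(\theta)$. So it is eventually an isomorphism. From then on \eqref{eq:langton} splits, and $T^{m+1}\cong T^m\langle\delta\rangle$. In particular, the weights of $T^m$ tend to $+\infty$.

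Let $E^\infty$ be the homotopy limit of the $E^m$ in the derived category of quasi-coherent graded $\cR$-modules. Taking a graded piece is a right adjoint, so the limit is computed degree by degree. Below any given weight the tower is eventually constant. It follows that the weights of $E^\infty$ are bounded below, and that $\bar E^\infty\to\bar E^{m+1}\to S^m$ is an isomorphism for $m\gg0$.

Each $\cH^p(E^\infty)/t$ embeds into $\cH^p(S^m)$. By the graded Nakayama lemma, $E^\infty$ is bounded and coherent. The cone $E'$ of $E^\infty\to E^m$ has $\bar E'\cong T^m$.

\smallskip
\noindent\textbf{Step 3}: In either case we have a triangle $F\to(E^0)^\circ\to(E')^\circ$, where $F\in\cP^\circ(\theta)$, $\theta\leq\phi^+(\bar E^0)$ and $\bar E'\in\cP(<\theta)$. If the process stopped, then $E'=0$. The mass of $\bar E'$ is smaller than that of $\bar E^0$ by at least a fixed positive amount. By induction, HN filtrations exist.

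Together with Step 1, this shows that $\cP^\circ$ is a slicing. Its compatibility with the central charge and the support property follow from $[\bar E]=[E^\circ]$. Step 1 also gives
\[
\phi^-(\bar E)\leq\phi^-(E^\circ)\leq\phi^+(E^\circ)\leq\phi^+(\bar E)\qquad\text{whenever }E^\circ\neq0.
\]
The construction commutes with twists and grading shifts. So properties (a)--(c) are inherited.
\end{proof}

\section{Complete intersections}\label{sec:ci}

For $g\in\cS_n$, let $y(g)$ be the smallest imaginary part of a root of $g$.

\begin{Prop}\label{prop:compact}
Let $(X,H)$ be as in Theorem \ref{thm:main}, and let $\mathcal K\subset\cS_n$ be compact and connected. There is a continuous family of stability conditions $\sigma_g$ on $X$, for $g\in\mathcal K$, with respect to $\Lambda_H$ and with central charges $Z_g$. Each $\sigma_g$ has skyscraper sheaves of phase $0$, has the Bayer property for $\cO_X(H)$, and satisfies
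\begin{equation}\label{eq:twist}
d(\sigma_g,\sigma_g\otimes\cO_X(H))\leq n/y(g).
\end{equation}
\end{Prop}

\begin{proof}
\textbf{Step 1}: \emph{A cover of $X$.}
After a translation we may assume that $\Theta$ is symmetric. Embed $A\subset\bP^{N_0}$ by $\Theta^4$, so that $Y\subset P'\coloneqq\prod_{b=0}^s\bP^{N_b}$. We omit the factor $b=0$ when $A$ is a point. On the factors with $b\geq1$, choose coordinates such that $X$ is transverse to all intersections of coordinate hyperplanes.

Let $q$ be a large power of $4$. Let $f\colon Y\to Y$ be multiplication by $2\sqrt q$ on $A$, and the $q$-th power map on the other factors. Such maps are used to rescale the volume in \cite{BMS16,BMSZ17,Li26}. Then
\[
f^*(\Theta^{a_0}\boxtimes\cO(a_1,\dots,a_s))=\cO_{P'}(qa_0,\dots,qa_s)|_Y .
\]
The scheme $\tilde X=f^{-1}(X)$ is smooth of dimension $n$, possibly disconnected. It is cut out in $Y$ by sections $s_u$ of $\mathcal N_u^q$, where the $\mathcal N_u$ are nef line bundles on $P'$ independent of $q$. For large $q$ these sections extend to $P'$. Similarly $f^*H=q\tilde H$, where $\tilde H=\cO_{P'}(a)$ is very ample and independent of $q$.

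Choose $n+1$ sections of $\tilde H$ with no common zero on $\tilde X$. The graph of the resulting map to $\bP^n$ is an embedding
\[
\jmath\colon\tilde X\hookrightarrow P\coloneqq\bP^n\times P',\qquad\jmath^*\cO(1,0)=\jmath^*\cO(0,a)=\tilde H.
\]
Let $\cB$ be the algebra \eqref{eq:root} on $P$, and let $\tau_G$ be the good family given by Theorem \ref{thm:root}.

\smallskip
\noindent\textbf{Step 2}: \emph{The polynomial.}
The class
\[
\vartheta=\td(\bP^n)\td(\bP^{N_0})\prod_u\td(\mathcal N_u)
\]
is independent of $q$. Let $\vartheta(\partial)$ be the operator obtained by replacing each hyperplane class by the corresponding partial derivative. Fix $0<\epsilon<\frac12\min_{\mathcal K}y(g)$. For $g\in\mathcal K$, put
\[
G^\flat(x,y)=q^ng\Big(\frac xq+i\epsilon\Big)\prod_b(y_b-i\epsilon qa_b)^{N_b},\qquad G=\vartheta(\partial)G^\flat .
\]
As $q\to\infty$, we have
\[
q^{-\dim P}G(qx,qy)\longrightarrow g(x+i\epsilon)\prod_b(y_b-i\epsilon a_b)^{N_b}\in\cS(P),
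\]
uniformly on $\mathcal K$. So for large $q$ we have $G\in\cS(P)$, and all first derivatives of $G$ have norm $O(1/q)$ for $\|\cdot\|_G$. Moreover, $q\|\partial_xG\|_G\leq2n/y(g)+o(1)$. By Definition \ref{def:good}, for every fixed line bundle $L$ on $P$ and for large $q$,
\begin{equation}\label{eq:small}
d(\tau_G,\tau_G\otimes L)=O(1/q),\qquad d(\tau_G,\tau_G\otimes\cO(q,0))\leq n/y(g).
\end{equation}

\smallskip
\noindent\textbf{Step 3}: \emph{Restriction to $\tilde X$.}
Let $F\colon\Db(\tilde X)\to\Db(\cB)$ send $E$ to $\jmath_*E$, placed in degree $0$, with all $v_u$ acting by zero. Its left adjoint is the degree $0$ part of $-\otimes^{\mathbf L}_\cB\cO_{\tilde X}$.

The preimage of $\bP^n\times Y$ in $\Spec\cB$ is finite and flat over $\bP^n\times Y$, hence Cohen--Macaulay. In it, the $v_u$ form a regular sequence cutting out $\bP^n\times\tilde X$. In the latter, the graph is the zero scheme of a regular section of $T_{\bP^n}(-1)\boxtimes\tilde H$. So $\cO_{\tilde X}$ is the derived tensor product of $\cB\otimes\cO_{\bP^n\times Y}$ with these two Koszul complexes.

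Now resolve the ideal of $Y$ in $P'$, and the bundles $\Omega^p_{\bP^n}(p)$ for $p\geq1$, by finite complexes of sums of line bundles. This expresses $\cO_{\tilde X}$ as an iterated extension of $\cB$ and of grading shifts of objects $\cB\otimes L[p]$ with $p\geq1$. Here $L$ belongs to a finite set of line bundles independent of $q$. By \eqref{eq:small} and Definition \ref{def:good}.(c), tensoring with $\cO_{\tilde X}$ preserves $\cP_{\tau_G}(\geq\theta)$ for large $q$.

Lemma \ref{lem:induce} gives a stability condition $\tilde\sigma_g$ on $\tilde X$, continuous in $g$. It has the Bayer property for all nef line bundles on $P$ and satisfies \eqref{eq:small}.

\smallskip
\noindent\textbf{Step 4}: \emph{The central charge.}
We have $\td(\tilde X)=\prod_{b\geq1}\td(\bP^{N_b})/\prod_u\td(\mathcal N_u^q)$. Grothendieck--Riemann--Roch and \eqref{eq:mutodd} give
\[
\ch(\mu[\jmath_*E])=\vartheta^{-1}\jmath_*\ch(E).
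\]
Regard $Z_G$ as a linear form on cohomology. Multiplying its argument by a hyperplane class corresponds to differentiating $G$. So the central charge of $\tilde\sigma_g$ is $Z_{G^\flat}(\jmath_*\ch E)$.

Write $q^ng(x/q+i\epsilon)=\xi(\partial_x)x^n$ for a polynomial $\xi$. Then
\[
G^\flat=\xi(\partial_x)\exp\Big(-i\epsilon q\sum_ba_b\partial_{y_b}\Big)\Big(x^n\prod_by_b^{N_b}\Big).
\]
Hence the central charge is a positive multiple of $\int_{\tilde X}\xi(\tilde H)e^{-i\epsilon q\tilde H}\ch(E)$. Since $\xi(\partial_x)e^{-i\epsilon q\partial_x}x^n=q^ng(x/q)$, it is a positive multiple of
\begin{equation}\label{eq:charge}
\sum_lg^{(l)}(0)\,(q\tilde H)^{n-l}\ch_l(E)=\sum_lg^{(l)}(0)\,(f^*H)^{n-l}\ch_l(E).
\end{equation}

\smallskip
\noindent\textbf{Step 5}: \emph{Descent to $X$.}
By \eqref{eq:small}, we can apply (F6) with $L=\tilde H$ on each connected component of $\tilde X$. After an even shift on each component, all skyscraper sheaves have phase $0$. The deck transformations of $f$ preserve \eqref{eq:charge}, and they preserve $\tilde H$ up to $\Pic^0$. So $\tilde\sigma_g$ is invariant under them, by (F5) and (F6).

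\smallskip
\noindent\textit{Claim}: For $E\in\Db(\tilde X)$, the object $f^*f_*E$ is a direct summand of an iterated extension of objects $\gamma^*E\otimes L^{-1}$. Here $\gamma$ is a deck transformation and $L$ is a nef line bundle on $P'$.

The functor $f^*f_*$ has the structure sheaf of the fibre product as its kernel. For the isogeny, the fibre product is the disjoint union of the graphs of the deck transformations. For the power map of $\bP^N$, consider
\[
\Sigma=\{x_0^q=x_0'^{\,q},\dots,x_N^q=x_N'^{\,q}\}\subset\bP^{2N+1}.
\]
It is an \'etale cover of degree $q$ of the fibre product. So the kernel is a direct summand of the push-forward of $\cO_\Sigma$. Factoring each equation into linear forms gives a filtration of $\cO_\Sigma$. Its quotients are the sheaves $\cO(-l)$, with $l\geq0$, on the linear spaces $\{x'=\gamma x\}$. These sheaves are flat over the target of the power map. So the filtration is preserved by taking products and by base change to $X$. The claim follows.

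\smallskip
By the claim, the invariance and the Bayer property, Lemma \ref{lem:induce} applies to $f^*\colon\Db(X)\to\Db(\tilde X)$. By \eqref{eq:charge}, the induced central charge is a positive multiple of $Z_g$, and we rescale it. The class $\lambda_H(E)$ is a linear function of $[\jmath_*f^*E]\in K(P)$, so the support property holds with respect to $\Lambda_H$. Finally, $f^*\cO_X(H)=\jmath^*\cO(q,0)$. So the Bayer property and \eqref{eq:twist} follow from Step 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $m$ such that $mH$ is very ample, and $g_0\in\cS_n$ with $y(g_0)>mn$. Exhaust $\cS_n$ by connected compact sets containing $g_0$ whose interiors cover it. By \eqref{eq:twist} and (F6), the families given by Proposition \ref{prop:compact} agree at $g_0$. By (F1), they glue to a continuous family $\sigma_g$ on $\cS_n$.

The families $\sigma_g\otimes\cO_X(H)$ and $\sigma_{g(x-1)}$ have the same central charges. They agree at $g_0$ by (F6), hence everywhere by (F1).

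For $g\in\cS_n$, $\rho>0$ and $0\leq\theta<1$, raise all phases of $\sigma_g$ by $\theta$ and multiply its central charge by $\rho e^{i\pi\theta}$. Let $\Stab^*_H(X)$ be the set of these stability conditions. It is the image of a continuous section over $\UUU_n$ of the central charge map, which proves (a). The previous paragraph proves (b).
\end{proof}

\section{Threefold case}\label{sec:3fold}

Let $n=3$ and $\ch^\beta=e^{-\beta H}\ch$. Let $\Coh^\beta(X)$ be the tilt of $\Coh(X)$ at the value $\beta$ of the slope $\mu_H=H^2\ch_1/H^3\ch_0$. Tilt stability on $\Coh^\beta(X)$ is defined by the slope
\[
\nu_{\alpha,\beta}=\frac{H\ch_2^\beta-\frac{\alpha^2}2H^3\ch_0}{H^2\ch_1^\beta}.
\]
It is shown in \cite[Section 7]{Li25} that \eqref{eq:bmt} implies Conjecture \ref{conj}, and the converse is indicated in \cite[Remark 1.4]{Li25}. Corollary \ref{cor:bmt} needs this converse, so we prove it. Step 2 below follows the method of Cheng and Feyzbakhsh \cite[Section 3]{CF26}.

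\begin{Prop}\label{prop:bmt}
If a polarized threefold $(X,H)$ satisfies Conjecture \ref{conj}, then \eqref{eq:bmt} holds for every $\nu_{\alpha,\beta}$-stable object of slope zero.
\end{Prop}

\begin{proof}
For $a>\alpha^2/6$, consider
\[
Z=-\ch_3^\beta+aH^2\ch_1^\beta+i\big(H\ch_2^\beta-\tfrac{\alpha^2}{2}H^3\ch_0\big).
\]
Then $-Z\in\UUU_3$. We obtain a continuous family of stability conditions with these central charges, in which skyscraper sheaves are stable of phase $1$. Put $t=(t_1,t_2)=(\beta-\alpha,\beta+\alpha)$ and denote the slicing by $\cP_t$. The heart $\cA_t=\cP_t((0,1])$ and the slice $\cP_t(1)$ do not depend on $a$ \cite[Lemmas 2.9 and 2.10]{Li25}.

Call $t$ \emph{generic} if $\Im Z$ vanishes on $\Lambda_H$ only at classes $(0,0,0,*)$. Generic values are dense. For them, $\cP_t(1)$ consists of the sheaves of finite length, by \cite[Theorem 1.3.(3)]{Li25}.

\smallskip
\noindent\textbf{Step 1}: If $t$ is generic and $t_1<s_1<t_2<s_2$, then $\cP_t(\leq0)\subset\cP_s(\leq0)$. Equivalently, $\cP_s(>0)\subset\cP_t(>0)$.

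Let $R>s_2$. By \cite[Theorem 8.4]{Li25}, the reduced stability conditions with roots $(t_1,t_2,R)$ and $(s_1,s_2,+\infty)$ are related by $\lesssim$. This means that objects of phases $\geq0$ for the second have phases $>0$ for the first. Letting $R\to\infty$ gives $\cP_s(\geq0)\subset\cP_t(\geq0)$, and hence $\cP_t(<0)\subset\cP_s(<0)$. Also $\cP_t(0)\subset\cP_s(0)$, since $t$ is generic.

\smallskip
\noindent\textbf{Step 2}: If $\alpha$ is large, independently of $\beta$, then $\Coh^\beta(X)\subset\cP_t((-1,1])$.

Let $mH$ be very ample and take $a=\alpha^2/2$. By \cite[Proposition 8.5]{Li25}, twisting by $mH$ raises phases by less than $1$ once $\alpha$ is large. So the stability condition restricts to every smooth $S\in|mH|$, by Lemma \ref{lem:induce}. On $S$, points are stable of phase $1$, and $\Im Z$ vanishes at slope $\beta+m/2$. Hence the objects of the restricted heart $\cA_S$ have cohomology only in degrees $-1$ and $0$. Their $\cH^{-1}$ is torsion-free with slopes $\leq\beta+m/2$, and their $\cH^0$ has slopes $\geq\beta+m/2$ \cite[Section 10]{Bri08}.

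Let $E\in\cA_t$. The two restriction triangles give $E|_S\in\cA_S[\geq0]$ and $E(mH)|_S\in\cA_S[\leq1]$. Choose $S$ general with respect to $E$. Then $\cH^l(E)$ has finite length for $l\notin[-2,0]$, and so does the torsion of $\cH^{-2}(E)$. These sheaves vanish, because skyscraper sheaves lie in $\cA_t$. Moreover, $\cH^{-2}(E)$ has slopes $\leq\beta-m/2$, and $\cH^0(E)$ has slopes $\geq\beta+m/2$. So $E\in\langle\Coh^\beta(X)[1],\Coh^\beta(X)\rangle$, which is equivalent to the claim.

\smallskip
\noindent\textbf{Step 3}: Keep $\alpha$ large, and let $F$ be a slope semistable torsion-free sheaf. Then $F\in\cP_t(>-1)$ if $\mu_H(F)>t_1$, and $F\in\cP_t(\leq0)$ if $\mu_H(F)<t_2$.

By Step 2, every object of $\Coh^\beta(X)$ has a subobject in $\cA_t$ with quotient in $\cA_t[-1]$. By the Bogomolov inequality, $\Im Z<0$ on nonzero torsion-free sheaves with all slopes in $(t_1,t_2)$.

Suppose that $t_1<\mu_H(F)\leq\beta$. Every quotient of $F[1]$ in $\Coh^\beta(X)$ has the form $F'[1]$, where $F'$ is torsion-free with slopes in $[\mu_H(F),\beta]$. So no nonzero quotient lies in $\cA_t[-1]$. Suppose that $\beta<\mu_H(F)<t_2$. Every subobject of $F$ is a torsion-free sheaf with slopes in $(\beta,\mu_H(F)]$. So no nonzero subobject lies in $\cA_t$. The other cases follow directly from Step 2.

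\smallskip
\noindent\textbf{Step 4}: The inclusion $\Coh^\beta(X)\subset\cP_t((-1,1])$ holds for every generic $t$.

Choose generic $s$ and $s'$ with $s_1'\ll t_1<s_1<\beta<s_2'<t_2\ll s_2$. By Steps 2 and 3, we have $\Coh^\beta(X)\subset\cP_s(>-1)\cap\cP_{s'}(\leq1)$. Now apply Step 1.

\smallskip
\noindent\textbf{Step 5}: Let $t$ be generic. By Step 4, an object $E\in\Coh^\beta(X)$ has a subobject $E'\in\cA_t$ with quotient $E''\in\cA_t[-1]$. If $E'\neq0$, then $\nu_{\alpha,\beta}(E')\geq0$. If $E''\neq0$, then $\nu_{\alpha,\beta}(E'')<0$, because $\cP_t(0)\cap\Coh^\beta(X)=0$. So a tilt stable object lies in $\cA_t$ if its slope is positive, and in $\cA_t[-1]$ if its slope is negative.

Finally, let $(\alpha,\beta)$ be arbitrary, and let $E$ be $\nu_{\alpha,\beta}$-stable of slope zero. Tilt stability is open \cite[Appendix B]{BMS16}, and the slope of $E$ takes both signs at nearby generic parameters. By continuity,
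\[
E\in\cP_t([0,1])\cap\cP_t([-1,0])=\cP_t(0).
\]
Thus $\ch_3^\beta(E)<aH^2\ch_1^\beta(E)$ for every $a>\alpha^2/6$, which is \eqref{eq:bmt}.
\end{proof}

\begin{thebibliography}{GRRZ26}

\bibitem[AG03]{AG03} L.~\'Alvarez-C\'onsul and O.~Garc\'ia-Prada, \emph{Dimensional reduction and quiver bundles}, J. Reine Angew. Math. 556 (2003).

\bibitem[AJS03]{AJS03} L.~Alonso Tarr\'io, A.~Jerem\'ias L\'opez and M.~J.~Souto Salorio, \emph{Construction of t-structures and equivalences of derived categories}, Trans. Amer. Math. Soc. 355 (2003).

\bibitem[BGG78]{BGG78} I.~N.~Bernstein, I.~M.~Gelfand and S.~I.~Gelfand, \emph{Algebraic vector bundles on $\bP^n$ and problems of linear algebra}, Funct. Anal. Appl. 12 (1978).

\bibitem[BMS16]{BMS16} A.~Bayer, E.~Macr\`i and P.~Stellari, \emph{The space of stability conditions on abelian threefolds, and on some Calabi--Yau threefolds}, Invent. Math. 206 (2016).

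\bibitem[BMSZ17]{BMSZ17} M.~Bernardara, E.~Macr\`i, B.~Schmidt and X.~Zhao, \emph{Bridgeland stability conditions on Fano threefolds}, \'Epijournal G\'eom. Alg\'ebrique 1 (2017).

\bibitem[BMT14]{BMT14} A.~Bayer, E.~Macr\`i and Y.~Toda, \emph{Bridgeland stability conditions on threefolds I: Bogomolov--Gieseker type inequalities}, J. Algebraic Geom. 23 (2014).

\bibitem[Bri07]{Bri07} T.~Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. 166 (2007).

\bibitem[Bri08]{Bri08} T.~Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math. J. 141 (2008).

\bibitem[CF26]{CF26} Y.~Cheng and S.~Feyzbakhsh, \emph{Stability conditions on threefolds}, arXiv:2607.04788.

\bibitem[FLZ22]{FLZ22} L.~Fu, C.~Li and X.~Zhao, \emph{Stability manifolds of varieties with finite Albanese morphisms}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem[GRRZ26]{GRRZ26} F.~Giovenzana, A.-A.~Robotis, F.~Rota and V.~Zuliani, \emph{Stability conditions supported on Lefschetz classes}, arXiv:2608.16013.

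\bibitem[Ike21]{Ike21} A.~Ikeda, \emph{Mass growth of objects and categorical entropy}, Nagoya Math. J. 244 (2021).

\bibitem[Lan75]{Lan75} S.~Langton, \emph{Valuative criteria for families of vector bundles on algebraic varieties}, Ann. of Math. 101 (1975).

\bibitem[Li19]{Li19} C.~Li, \emph{Stability conditions on Fano threefolds of Picard number 1}, J. Eur. Math. Soc. 21 (2019).

\bibitem[Li25]{Li25} C.~Li, \emph{A real reduction of the manifold of Bridgeland stability conditions}, arXiv:2506.21995.

\bibitem[Li26]{Li26} C.~Li, \emph{A remark on stability conditions on smooth projective varieties}, arXiv:2601.22994.

\bibitem[Liu21]{Liu21} Y.~Liu, \emph{Stability conditions on product varieties}, J. Reine Angew. Math. 770 (2021).

\bibitem[LLL+26]{LLL26} C.~Li, Zh.~Liu, Zi.~Liu, E.~Macr\`i, A.~Perry, P.~Stellari and X.~Zhao, \emph{Stability conditions and moduli spaces on projective families}, arXiv:2607.28411.

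\bibitem[LLPZ26]{LLPZ26} C.~Li, Zh.~Liu, A.~Perry and X.~Zhao, \emph{Generalized Bogomolov--Gieseker inequalities via Frobenius}, arXiv:2610.18595.

\bibitem[LMP+25]{LMP25} C.~Li, E.~Macr\`i, A.~Perry, P.~Stellari and X.~Zhao, \emph{Stability conditions on products of curves and Hilbert schemes of surfaces}, arXiv:2512.14207.

\bibitem[Mac07]{Mac07} E.~Macr\`i, \emph{Stability conditions on curves}, Math. Res. Lett. 14 (2007).

\bibitem[Mac14]{Mac14} E.~Macr\`i, \emph{A generalized Bogomolov--Gieseker inequality for the three-dimensional projective space}, Algebra Number Theory 8 (2014).

\bibitem[MP16]{MP16} A.~Maciocia and D.~Piyaratne, \emph{Fourier--Mukai transforms and Bridgeland stability conditions on abelian threefolds II}, Internat. J. Math. 27 (2016).

\bibitem[OAI26]{OAI26} OpenAI, \emph{Prescribed large-volume charges on threefolds with trivial canonical bundle}, preprint (2026), \texttt{github.com/openai/math}.

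\bibitem[Pol07]{Pol07} A.~Polishchuk, \emph{Constant families of t-structures on derived categories of coherent sheaves}, Mosc. Math. J. 7 (2007).

\bibitem[RS02]{RS02} Q.~I.~Rahman and G.~Schmeisser, \emph{Analytic theory of polynomials}, Oxford University Press, 2002.

\bibitem[Sch14]{Sch14} B.~Schmidt, \emph{A generalized Bogomolov--Gieseker inequality for the smooth quadric threefold}, Bull. Lond. Math. Soc. 46 (2014).

\bibitem[Sch17]{Sch17} B.~Schmidt, \emph{Counterexample to the generalized Bogomolov--Gieseker inequality for threefolds}, Int. Math. Res. Not. IMRN (2017).

\bibitem[Sim10]{Sim10} C.~Simpson, \emph{Iterated destabilizing modifications for vector bundles with connection}, Contemp. Math. 522 (2010).

\end{thebibliography}
\end{document}
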